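\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Search}{\textsc{Search}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\fh}{fh}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\tr}{tr}

\title{Asymmetric Convex Intersection Testing\\ below the $d^{\Theta(d)}$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \emph{asymmetric convex intersection testing} (ACIT), the input consists of $n$ points and $m$ halfspaces in $\R^d$. The task is to decide whether some point in the convex hull of the former lies in all of the latter. Barba and Mulzer solved it deterministically in $d^{O(d)}(n+m)$ time.

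We reduce the deterministic running time to $(\log d)^{O(d)}(n+m)$. The same algorithm solves linear programs with $d$ variables and $n$ constraints in $(\log d)^{O(d)}n$ time, improving Chan's bound of $O(d)^{d/2}(\log d)^{3d}n$. With randomization, we solve ACIT in $O(d^2(n+m))+d^{O(1)}$ expected time. All bounds hold on the real RAM without general position. Small subproblems are passed to the recent strongly polynomial algorithm for linear programming.
\end{abstract}

\section{Introduction}

Let $P$ be a set of $n$ points and $\HH$ a set of $m$ closed halfspaces in $\R^d$, where $d\ge3$. Write $\ch(P)$ for the convex hull of $P$, and $\fh(\HH)$ for the intersection of the halfspaces, which we take to be nonempty. ACIT asks for a point common to $\ch(P)$ and $\fh(\HH)$ or, if there is none, for a hyperplane that separates them. Neither description can be converted cheaply into the other, so an efficient algorithm has to work with both.

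Barba and Mulzer~\cite{BM} introduced the problem and gave a deterministic algorithm with running time $d^{O(d)}(n+m)$. They did not expect a substantial improvement, since the fastest deterministic linear-time algorithms for linear programming have the same kind of dependence on $d$. Linear programming has since been shown to be strongly polynomial~\cite{OpenAI,LTF}. The running time is a high power of the number of constraints, however, and we know of no deterministic bound of the form $d^{o(d)}n$ for either problem. Section~\ref{sec:existing} reviews this work.

We obtain the deterministic bound
\[
(\log d)^{O(d)}(n+m)=2^{O(d\log\log d)}(n+m)
\]
for ACIT (Theorem~\ref{thm:main}), and the corresponding bound for linear programming (Corollary~\ref{cor:lp}). A much simpler argument gives the randomized bound $O(d^2(n+m))+d^{O(1)}$ (Theorem~\ref{thm:rand}).

The main step is to find a point that violates few constraints without computing an $\eps$-net. In Section~\ref{sec:tools}, we construct a decision tree that certifies most of the constraints with $L=d\log^{O(1)}d$ linear queries. In Section~\ref{sec:alg}, we use convexity to search this tree along only about $\binom Ld=(\log d)^{O(d)}$ of its paths. Radon's theorem then removes the remaining violations.

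\section{What existing tools give}\label{sec:existing}

\subsubsection*{Linear programming in low dimension}

Megiddo~\cite{Megiddo} solved linear programs in linear time for fixed $d$. He finds the side of a hyperplane that contains the solution by solving a problem inside the hyperplane, and our search does the same. Clarkson~\cite{Clarkson} gave a randomized algorithm that repeatedly solves a sample and retains the few violated constraints. Chazelle and Matou\v{s}ek~\cite{CM} derandomized it with $\eps$-nets, and Chan~\cite{Chan} improved their bound to $O(d)^{d/2}(\log d)^{3d}n$. Barba and Mulzer apply such pruning alternately to the points and to the halfspaces, and we keep this primal-dual pattern. They also describe a randomized approach due to Chan, with expected time $d^{O(d)}(n+m)$.

\subsubsection*{Strongly polynomial linear programming}

The following theorem is the only non-classical result that we use without proof. The first polynomial bound is due to OpenAI~\cite{OpenAI}. Both sources are recent preprints, and any polynomial bound would serve.

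\begin{theorem}[{Li, Tang, and Fang~\cite[Theorem~1]{LTF}}]\label{thm:lp}
A linear program with $s\ge1$ inequalities, $t$ variables, and arbitrary real coefficients can be solved deterministically with $O(ts^2+s^{50})$ arithmetic operations and comparisons. The algorithm returns an optimal solution, or a certificate of unboundedness or infeasibility.
\end{theorem}

This solves ACIT in $(n+m+d)^{O(1)}$ time. For $n=m=d^{\delta d}$ with fixed $\delta>0$, both this bound and that of~\cite{BM} are $d^{\Omega(d)}n$. It is also not enough to use Theorem~\ref{thm:lp} as a base case in the earlier deterministic algorithms. They need $\eps$-nets with $\eps=O(1/d)$, and the known constructions spend $d^{\Omega(d)}$ time per point.

\subsubsection*{Point location and the Forster transform}

A Forster transform~\cite{Forster} is a linear map that spreads the directions of a set of vectors evenly. Diakonikolas, Tzamos, and Kane~\cite{DTK} approximate it in randomized strongly polynomial time, and Dadush and Ramachandran~\cite{DR} do so deterministically. Neither running time is linear in $n$. Our Lemma~\ref{lem:balance} follows the potential function and the two cases of~\cite{DTK}. We add a median fit, which makes the number of steps independent of $n$.

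Kane, Lovett, and Moran~\cite{KLM} applied the transform to point location among hyperplanes. Hopkins, Kane, Lovett, and Mahajan~\cite{HKLM} obtained \emph{randomized} decision trees of depth nearly linear in $d$. From them we take the idea of settling a $k/d$ fraction of the hyperplanes with about $k$ queries, where $k$ is determined by a gap among the margins. Our tree is deterministic and has to be computable in linear time. It exploits a feature of feasibility problems: the sign of an input constraint can be imposed, so it need not be queried.

\section{Geometric Preliminaries}\label{sec:tools}

We work on the real RAM with the four arithmetic operations and comparisons. Vectors lie in $\R^D$, and we write $\ell=\lceil\log_2D\rceil$. By appending zero coordinates, we may assume that $D$ exceeds any absolute constant, and we use this without further mention. Sets of vectors are multisets. The norm $\|\cdot\|$ is Euclidean for vectors and Frobenius for matrices, and $\succeq$ is the semidefinite order.

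\subsection{Cones, Conflicts, and Radon Points}

For finite $G\subset\R^D$, let $\fh(G)=\{x\mid\ip ax\ge0\text{ for all }a\in G\}$. A point $x$ \emph{conflicts} with $a$ if $\ip ax<0$.

Fix $c\in\R^D$. An \emph{instance} is a pair $(U,A)$ of finite subsets of $\R^D$, and its \emph{size} is $\max\{|U|,|A|\}$. Put
\[
K_U=\{x\in\cone(U)\mid\ip cx=1\},\qquad K'_A=c+\cone(A).
\]
A \emph{primal solution} is a point of $K_U\cap\fh(A)$. A \emph{dual solution} is a point of $K'_A\cap\fh(-U)$. To \emph{solve} an instance is to find a solution of either kind.

\begin{lemma}\label{lem:dual}
Every instance has a primal solution or a dual solution, but not both. ACIT reduces to solving an instance with $D=d+1$, $|U|=n$, and $|A|=m$.
\end{lemma}

\begin{proof}
View $U$ and $A$ as matrices of column vectors. There is no primal solution exactly if $\lambda\ge0$ and $A^TU\lambda\ge0$ imply $c^TU\lambda\le0$. By Farkas' lemma, this holds exactly if $U^T(c+A\mu)\le0$ for some $\mu\ge0$.

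For ACIT, take $c=e_{d+1}$ and $U=\{(p,1)\mid p\in P\}$. Put $(-a,b)$ into $A$ for each halfspace $\ip az\le b$ of $\HH$. A primal solution is a point $(z,1)$ with $z\in\ch(P)\cap\fh(\HH)$. For a dual solution $y$, the affine function $z\mapsto\ip y{(z,1)}$ is at most $0$ on $\ch(P)$ and at least $1$ on $\fh(\HH)$.
\end{proof}

\begin{lemma}\label{lem:radon}
Given $D+2$ points in $\R^D$, we can find in $O(D^3)$ time a point $x$ in their convex hull such that every vector in conflict with $x$ is in conflict with at least two of them.
\end{lemma}

\begin{proof}
An affine dependence splits the points into two groups whose convex hulls share a point $x$, their \emph{Radon point}. An open halfspace containing $x$ contains a point of each group.
\end{proof}

\subsection{Frames}

Let $r\le D$. For nonzero $a\in\R^r$, write $\hat a=a/\|a\|$. For a set $G$ of $n$ such vectors, let $M(G)=\frac1n\sum_{a\in G}\hat a\hat a^T$. This matrix has trace $1$. Unit vectors will enter our computations only through quadratic expressions such as $\hat a\hat a^T$, so no square roots are needed.

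For a sequence $b_1,\dots,b_J$ of nonzero vectors, let $\Pi_j=I-\hat b_j\hat b_j^T$. We call $\Pi=\Pi_J\cdots\Pi_1$ the \emph{product} of the sequence, and we call the sequence a \emph{frame} if $\|\Pi\|\le1/2$. Since $x-\Pi x=\sum_j\Pi_J\cdots\Pi_{j+1}(x-\Pi_jx)$, a frame satisfies
\begin{equation}\label{eq:frame}
\|x\|\le2\sum_{j=1}^J|\ip{\hat b_j}x|\qquad\text{for all }x\in\R^r.
\end{equation}
Appending a vector $a$ to a sequence lowers $\|\Pi\|^2$ by $\ip{\Pi\Pi^T}{\hat a\hat a^T}$. Thus, if $M(G)\succeq\gamma I$, appending a uniformly random $a\in G$ multiplies $\|\Pi\|^2$ by at most $1-\gamma$ in expectation. This is the calculation behind the randomized Kaczmarz method~\cite{SV}.

\begin{lemma}\label{lem:frames}
Suppose that $M(G)\succeq\gamma I$ and that $J=2\ell/\gamma$ is an integer. In $O(JD^3n)$ time, we can find between $n/2$ and $2n$ frames of length $J$ in $G$ that together use each element at most $2J$ times.
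\end{lemma}

\begin{proof}
Duplicate some elements once, so that the size becomes a power of two $n'<2n$. Then $M\succeq(\gamma/2)I$. We grow $n'$ sequences. In each of $J$ steps, we match the sequences with the $n'$ elements and append each element to its partner.

To find the matching, store the matrices $\Pi\Pi^T$ in the leaves of one complete binary tree, and the matrices $\hat a\hat a^T$ in the leaves of another. Each inner node stores the sum of its children. Match the two roots. Whenever two inner nodes are matched, match their children in the way that gives the larger sum of inner products. This sum is at least half the inner product of the parents. Hence the inner products of the matched leaves add up to at least $1/n'$ times that of the roots, and so to at least $(\gamma/2)\sum\|\Pi\|^2$.

After $J$ steps, the average of $\|\Pi\|^2$ is at most $re^{-\ell}\le1/8$. So at least half of the sequences are frames, and we keep these.
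\end{proof}

\subsection{Balancing in Linear Time}

A set $G\subset\R^r$ is \emph{balanced} if $M(G)\succeq I/(2r)$.

\begin{lemma}\label{lem:balance}
Given $n$ nonzero vectors in $\R^D$, we can find in $D^{O(1)}n$ time a subspace of some dimension $r\ge1$, at least $rn/D$ of the vectors that lie in it, and a linear isomorphism from the subspace to $\R^r$ that maps these vectors to a balanced set.
\end{lemma}

\begin{proof}
Set
\[
g=\frac1{8D^2},\qquad J=\frac{2\ell}g,\qquad\Gamma=\frac{80D^2J^2}g\ge g^{-3},\qquad\zeta=\Gamma^{-4}.
\]
We describe a step that takes an unbalanced set $G$ of $n$ vectors in $\R^r$ and runs in $D^{O(1)}n$ time. It has one of two outcomes.
\begin{itemize}
\item It finds an invertible linear map that lowers $\|M(G)\|^2$ by $D^{-O(1)}$.
\item It finds at least $r_1n/r$ vectors in a subspace of dimension $1\le r_1<r$, and we continue with these.
\end{itemize}
Since $0\le\|M(G)\|^2\le1$, there are only $D^{O(1)}$ steps, which proves the lemma.

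The matrix $M=M(G)$ has an eigenvalue below $1/(2r)$ and one that is at least $1/r$. So two consecutive eigenvalues differ by at least $4g$. Rotate the coordinates until the off-diagonal part of $M$ has norm at most $\zeta^2$. Jacobi's method does this in $D^{O(1)}$ time: repeatedly halve the largest off-diagonal entry by a plane rotation, chosen from a grid of $D^{O(1)}$ rational rotations. Sort the coordinates by their diagonal entries and split them at the gap. Vectors now have the form $(u,v)\in\R^{r_1}\times\R^{r_2}$, and for some $\lambda\ge0$,
\[
M=\begin{pmatrix}M_1&X^T\\X&M_2\end{pmatrix},\qquad M_1\succeq(\lambda+3g)I,\quad M_2\preceq\lambda I,\quad\|X\|\le\zeta^2.
\]

We will use the following estimate twice. Let $N_1\succeq(\lambda'+g)I$ and $N_2\preceq\lambda'I$, and let $\Delta_1,\Delta_2\succeq0$ both have trace $\tau$. Expanding the squares gives
\begin{equation}\label{eq:drop}
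\left\|\begin{pmatrix}N_1-\Delta_1&X'^T\\X'&N_2+\Delta_2\end{pmatrix}\right\|^2
\le\|N_1\|^2+\|N_2\|^2-2g\tau+2\tau^2+2\|X'\|^2.
\end{equation}
Let $\beta$ be the average of $\|u\|^2\|v\|^2$ over the unit vectors $\hat a=(u,v)$, $a\in G$.

\medskip\noindent\textbf{Case 1: $\beta\ge\zeta^2$.}
Multiply every $v$ by $\alpha=1+s$, where $s=g/100$. A unit vector gets squared length $\nu=1+(\alpha^2-1)\|v\|^2\in[1,\alpha^2]$. The new matrix has the form in~\eqref{eq:drop} with $N_i=M_i$. Here $\tau$ is the average of $(1-1/\nu)\|u\|^2$, so $s\beta\le\tau\le3s\beta$. Since $|\alpha/\nu-1|\le s$, we have $\|X'\|\le\zeta^2+s\sqrt\beta\le2s\sqrt\beta$. Thus $\|M\|^2$ drops by at least $2gs\beta-26s^2\beta\ge gs\zeta^2$.

\medskip\noindent\textbf{Case 2: $\beta<\zeta^2$.}
Let $G_1$ consist of the vectors with $\|u\|\ge\|v\|$, and let $G_2$ be the rest. Over the unit vectors, $\min\{\|u\|^2,\|v\|^2\}$ has average at most $2\zeta^2$. Hence $M$ is within $O(\zeta)$ of the block diagonal matrix with blocks
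\[
N_1=\frac1n\sum_{G_1}\hat u\hat u^T,\qquad N_2=\frac1n\sum_{G_2}\hat v\hat v^T.
\]
These satisfy the hypothesis of~\eqref{eq:drop}, and $N_1\succeq gI$. The gap gives $\tr M_1\ge r_1/r+3gr_1r_2/r$, so
\begin{equation}\label{eq:heavy}
|G_1|/n=\tr N_1\ge r_1/r+g.
\end{equation}

We will apply a map $(u,v)\mapsto(u,\alpha(v-Ru))$, for an $r_2\times r_1$ matrix $R$ and a possibly huge $\alpha$. From now on, scale the vectors of $G_1$ so that $\|u\|=1$. With the $1$-Lipschitz function $\psi(z)=\|z\|/\sqrt{1+\|z\|^2}$, define
\[
\tau(R,\alpha)=\frac1n\sum_{G_1}\psi\bigl(\alpha(v-Ru)\bigr)^2.
\]
Then $\tau(0,1)\le2\zeta^2$, and
\begin{equation}\label{eq:lip}
\sqrt{\tau(R',\alpha)}\le\sqrt{\tau(R,\alpha)}+\alpha\|R-R'\|.
\end{equation}

\emph{A fit that is good at every scale.}
Apply Lemma~\ref{lem:frames} with $\gamma=g$ to the $u$-parts of $G_1$. This gives at least $gn/2$ frames. For each frame $f$, let $R_f$ minimize $\sum_j\|v_j-R_fu_j\|^2$, where the sum is over the members of $f$. Let $R_0$ be the entrywise median of the $R_f$. We claim that for all $R$ and all $\alpha>0$,
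\begin{equation}\label{eq:robust}
\tau(R,\alpha)\le1/\Gamma\quad\Longrightarrow\quad\alpha^2\|R-R_0\|^2\le\Gamma\,\tau(R,\alpha).
\end{equation}
Write $\tau=\tau(R,\alpha)$ and $z_j=\alpha(v_j-Ru_j)$. The average of $\sum_j\psi(z_j)^2$ over the frames is at most $4J\tau/g$. So for more than half of the frames, this sum is at most $10J\tau/g\le1/2$, and hence $\sum_j\|z_j\|^2\le20J\tau/g$. For such a frame, apply~\eqref{eq:frame} to the rows of $R_f-R$, and then Pythagoras' theorem to the least squares fit:
\[
\alpha^2\|R_f-R\|^2\le4J\alpha^2\sum_j\|(R_f-R)u_j\|^2\le4J\sum_j\|z_j\|^2\le80J^2\tau/g.
\]
The square of each entry of $\alpha(R_0-R)$ therefore obeys the same bound, and~\eqref{eq:robust} follows. Together with~\eqref{eq:lip} and $\tau\le1$, it yields
\begin{equation}\label{eq:best}
\tau(R_0,\alpha)\le4\Gamma\,\tau(R,\alpha)\qquad\text{for all $R$ and $\alpha$.}
\end{equation}
Taking $(R,\alpha)=(0,1)$ in \eqref{eq:robust} and \eqref{eq:best} shows that $\|R_0\|\le1/2$ and $\tau(R_0,1)<\tau_0:=\Gamma^{-2}$.

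\emph{The scale.}
If fewer than $2\tau_0n$ vectors of $G_1$ have $v\ne R_0u$, then by~\eqref{eq:heavy} the subspace $v=R_0u$ gives the second outcome. Otherwise, let $\omega>0$ be the $\lceil2\tau_0n\rceil$-th largest value of $\|v-R_0u\|_\infty/\|u\|_\infty$ on $G_1$. We have $\tau(R_0,\alpha)\ge\tau_0$ for $\alpha=D/\omega$, and $\tau(R_0,\alpha)\le3\tau_0$ for $\alpha\le\tau_0/(D\omega)$. Halving $\alpha$ divides $\tau$ by at most $4$. So $O(\ell)$ halvings find an $\alpha$ with
\[
\tau_0\le\tau(R_0,\alpha)\le4\tau_0.
\]
Since $\tau$ is monotone in $\alpha$, we have $\alpha>1$.

\emph{The off-diagonal block.}
Let $\phi(z)=z/(1+\|z\|^2)$. Writing $z=\alpha(v-R_0u)$, set
\[
X_0=\frac1n\sum_{G_1}\phi(z)u^T,\qquad B=X_0N_1^{-1},\qquad R=R_0+B/\alpha.
\]
Then $\|X_0\|\le2/\Gamma$, $\|B\|\le2/(g\Gamma)$, and $\|R\|\le1$. We apply the map with this $R$ and $\alpha$.

A unit vector of $G_2$ is sent to a multiple of $(u/\alpha,v-Ru)$, which is within $2\|u\|$ of $(0,v)$. So, up to an error of $O(\zeta)$, the new matrix has the form in~\eqref{eq:drop}, with
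\[
\tau=\tau(R,\alpha),\qquad X'=\frac1n\sum_{G_1}\phi(z-Bu)u^T.
\]
By~\eqref{eq:best} and~\eqref{eq:lip}, we have $\Gamma^{-3}/4\le\tau\le16/(g\Gamma)^2\le g/2$. The derivative of $\phi(z)-z$ has operator norm at most $3\psi(z)^2$, so
\[
\|\phi(z-Bu)-\phi(z)+Bu\|\le3\|B\|\bigl(\psi(z)+\|B\|\bigr)^2.
\]
Since $X_0-BN_1=0$, it follows that $\|X'\|\le6\|B\|(4\tau_0+\|B\|^2)=O((g\Gamma)^{-3})=O(\Gamma^{-2})$. By~\eqref{eq:drop}, $\|M\|^2$ drops by at least $g\Gamma^{-3}/4-O(\Gamma^{-4})\ge g\Gamma^{-3}/8$.

Medians and the value $\omega$ are found by linear-time selection, so the step takes $D^{O(1)}n$ time.
\end{proof}

\subsection{A Representative Frame}\label{sec:rep}

Let $G\subset\R^r$ be a balanced set of $n$ vectors, scaled to have lengths in $[1/2,1]$. From here on, $J=4r\ell$. Given a frame $b_1,\dots,b_J$ in $G$ and $\xi\in\R^J$, the \emph{decoding} of $\xi$ is the $y\in\R^r$ that minimizes $\sum_j(\ip{b_j}y-\xi_j)^2$. By~\eqref{eq:frame} and Pythagoras' theorem,
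\begin{equation}\label{eq:decode}
|\ip{b_j}x-\xi_j|\le\delta\text{ for all }j\quad\Longrightarrow\quad\|x-y\|\le4J\delta.
\end{equation}
Let $\eta_i=D^{-3i}$. For $x\in\R^r$ and a sequence $S=(b_1,\dots,b_J)$, put
\[
k_i(x)=\frac rn\,\bigl|\{a\in G:|\ip ax|>\eta_i\}\bigr|,\qquad k_i^S(x)=\bigl|\{j:|\ip{b_j}x|>\eta_i\}\bigr|.
\]
The next lemma finds one frame with the following property: any point that is almost orthogonal to most of $G$ is almost orthogonal to most of the frame.

\begin{lemma}\label{lem:rep}
In $2^{O(D)}n$ time, we can find a frame $S$ of length $J$ in $G$ such that
\[
k_i^S(x)=O\bigl(\ell^4(1+k_{i+1}(x))\bigr)\qquad\text{whenever $\|x\|\le4$ and $1\le i\le4\ell$.}
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:frames} gives $p$ frames of length $J$, with $n/2\le p\le2n$. Fix $i$ and an integer $1\le\kappa\le D/\ell^3$. Let $\eta=\eta_{i+1}$ and $\rho=4J\eta$. Call $x$ \emph{sparse} if $\|x\|\le4$ and $k_{i+1}(x)\le\kappa$. We first cover the sparse points with few small balls.

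For each frame, decode every vector whose entries are multiples of $\eta$ in $[-4,4]$, at most $32\kappa\ell$ of them nonzero. Call the results \emph{candidates}. Since $\log(1/\eta)=O(\ell^2)$, each frame gives at most $q=2^{O(\kappa\ell^3)}=2^{O(D)}$ candidates. For sparse $x$, the average frame has at most $4J\kappa/r=16\kappa\ell$ members $b$ with $|\ip bx|>\eta$. So by Markov's inequality and~\eqref{eq:decode}, at least $p/2$ candidates lie within distance $\rho$ of $x$.

Sort the candidates in $[-5,5]^r$ into the cells of a grid of side $\rho$, by binary search in each coordinate and radix sort. Call a cell \emph{heavy} if it holds at least $3^{-r}p/2$ candidates. There are at most $2\cdot3^rq$ heavy cells. A ball of radius $\rho$ meets at most $3^r$ cells, so each sparse point is within $2D\rho$ of the center of a heavy cell. That center has at least $p/2$ candidates within distance $3D\rho$.

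Among the centers of heavy cells with this last property, choose a maximal set $Y$ with pairwise distances above $6D\rho$. The balls of radius $3D\rho$ around its points are disjoint, so $|Y|\le2q$. Every sparse point is within $8D\rho$ of $Y$.

For $y\in Y$, let $F_y=\{a\in G:|\ip ay|>9D\rho\}$. If $\|x-y\|\le8D\rho$, then, as $17D\rho\le\eta_i$,
\[
\{a:|\ip ax|>\eta_i\}\subseteq F_y\subseteq\{a:|\ip ax|>\eta_{i+1}\}.
\]
Let $\mathcal F_{i,\kappa}$ consist of the sets $F_y$ of size at most $\kappa n/r$. For each sparse $x$, one of these $2^{O(\kappa\ell^3)}$ sets contains all $a$ with $|\ip ax|>\eta_i$.

We now choose $S$ one element at a time, using a pessimistic estimator~\cite{Raghavan}. Suppose that $j$ elements have been chosen, that their product is $\Pi$, and that $h(F)$ of them lie in $F$. Put
\[
\Psi=4\Bigl(1-\frac1{2r}\Bigr)^{J-j}\|\Pi\|^2+\sum_{i,\kappa}\ \sum_{F\in\mathcal F_{i,\kappa}}2^{h(F)-C\kappa\ell^3}\Bigl(1+\frac\kappa r\Bigr)^{J-j}.
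\]
For a large enough constant $C$, we have $\Psi\le1$ at $j=0$. Appending a uniformly random element does not increase $\Psi$ in expectation. Hence, by trying all $n$ elements in each step, we keep $\Psi\le1$. At the end, $S$ is a frame, and $h(F)\le C\kappa\ell^3$ for all $F\in\mathcal F_{i,\kappa}$.

Given $x$ and $i$, let $\kappa=\max\{1,\lceil k_{i+1}(x)\rceil\}$. If $\kappa\le D/\ell^3$, then $k_i^S(x)\le C\kappa\ell^3$. Otherwise, $k_i^S(x)\le J\le4\kappa\ell^4$. All steps together take $2^{O(D)}n$ time.
\end{proof}

\subsection{A Shallow Decision Tree}

Let $G$ be a set of $n$ vectors in $\R^D$. A \emph{test tree} for $G$ has two kinds of inner nodes.
\begin{itemize}
\item A \emph{query} $\nu$ holds an arbitrary vector $h\in\R^D$. Its children $\nu^+$ and $\nu^-$ stand for the answers $\ip hx\ge0$ and $\ip hx\le0$.
\item An \emph{assumption} holds an element of $G$ and has one child.
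\end{itemize}
Let $Z_\nu$ be the closed cone defined by the answers on the path to $\nu$. A point \emph{reaches} $\nu$ if it lies in $Z_\nu$ and conflicts with no assumption above $\nu$.

\begin{lemma}\label{lem:tree}
There is a test tree for $G$ with the following properties.
\begin{enumerate}
\item[(i)] A point that reaches a leaf conflicts with at most $n/D^4$ elements of $G$.
\item[(ii)] Each path has $D^{O(1)}$ nodes, of which at most $L=O(D\ell^8)$ are queries.
\item[(iii)] Given the path to a node, we can compute the node in $2^{O(D)}n$ time.
\end{enumerate}
\end{lemma}

\begin{proof}
We describe the tree as a procedure that asks questions about an unknown point $x$. It maintains a set of \emph{open} vectors, initially the nonzero elements of $G$. The invariant is that a point reaching the current node conflicts only with open vectors. The procedure runs in rounds until at most $n/D^4$ vectors are open, which gives~(i).

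\emph{A round.}
Suppose that $n_t$ vectors are open at the start of round $t$. Apply Lemma~\ref{lem:balance} to them. This gives a balanced set $G'\subset\R^r$ of size $n'\ge rn_t/D$, which we scale as in Section~\ref{sec:rep}. Let $x'\in\R^r$ be the image of $x$ under the adjoint of the inverse isomorphism. An element of $G'$ conflicts with $x'$ exactly if its original conflicts with $x$, and linear queries about $x'$ are linear queries about $x$.

Compute the frame $S=(b_1,\dots,b_J)$ of Lemma~\ref{lem:rep} for $G'$, and assume all of its members. Then $s_j=\ip{b_j}{x'}\ge0$. Let $\sigma=\sum_js_j$, which is a linear function of $x$.

For the powers of two $1\le\kappa<2r$ in increasing order, and for $i=1,\dots,3\ell$, make the following \emph{attempt}, with $\eta=\eta_{i+1}$. Abandon it if it needs more than $C'\kappa\ell^6$ queries, where $C'$ is a large constant.
\begin{enumerate}
\item Descend a balanced binary tree on $\{1,\dots,J\}$. At an index set $T$, compare $\sum_{j\in T}s_j$ with $2J\eta\sigma$. On the answer ``$\le$'', set $\xi_j=0$ for all $j\in T$. On the answer ``$\ge$'', visit both halves of $T$; if $T=\{j\}$, instead use binary search in $[0,1]$ to find $\xi_j$ with $|s_j-\xi_j\sigma|\le\eta\sigma$.
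\item Let $y$ be the decoding of $\xi$, and let $F=\{a\in G':|\ip ay|>\eta_i/2\}$. The attempt \emph{succeeds} if $|F|\ge\kappa n'/(16r)$.
\end{enumerate}
Stop at the first success. If then some $a\in F$ has $\ip ay<0$, assume one such $a$. If no attempt succeeds, let $F=G'$. In either case, the round ends by removing $F$ from the open vectors.

\emph{The invariant.}
Let $x$ reach the end of the round. If $\sigma=0$, then $x'=0$ by~\eqref{eq:frame}, and nothing in $G'$ conflicts with it. So let $\sigma>0$ and $\bar x=x'/\sigma$. Then $1/J\le\|\bar x\|\le4$. Write $k_i=k_i(\bar x)$.

In any completed attempt, \eqref{eq:decode} gives $\|\bar x-y\|\le8J^2\eta_{i+1}\le\eta_i/2$. Hence $|F|\ge k_in'/r$, and for each $a\in F$ the numbers $\ip a{\bar x}$ and $\ip ay$ have the same nonzero sign. After a success, all these signs are positive, since otherwise $x$ would conflict with the last assumption. It remains to show that some attempt succeeds.

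As $G'$ is balanced, the average of $\ip a{\bar x}^2$ over $G'$ is at least $\|\bar x\|^2/(8r)$. Each term is at most $\|\bar x\|^2$, and $\eta_1^2\le\|\bar x\|^2/(16r)$. It follows that $1/16\le k_1\le k_2\le\dots\le r$. So there is an $i\le3\ell$ with $k_{i+2}\le2k_i$. Let $\kappa$ be the least power of two that is at least $\max\{1,k_i\}$. Then $\kappa\le16k_i$ and $\kappa<2r$.

In the attempt for this $\kappa$ and $i$, every set with the answer ``$\ge$'' contains a $j$ with $\ip{b_j}{\bar x}>\eta_{i+1}$. A binary search takes $O(\ell^2)$ queries. By Lemma~\ref{lem:rep}, the number of queries needed is
\[
O\bigl(\ell^2(1+k^S_{i+1}(\bar x))\bigr)=O\bigl(\ell^6(1+k_{i+2})\bigr)=O(\kappa\ell^6).
\]
So this attempt, if we get to it, is completed, and it has $|F|\ge k_in'/r\ge\kappa n'/(16r)$.

\emph{The depth.}
A round whose last attempt has parameter $\kappa$ makes $O(\kappa\ell^7)$ queries. Whatever the answers are, it removes at least $\kappa n_t/(16D)$ vectors. The fractions $(n_t-n_{t+1})/n_t$ add up to at most $1+\ln D^4$. So the last parameters of all rounds add up to $O(D\ell)$, which gives~(ii). For~(iii), run the procedure with the answers on the given path.
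\end{proof}

\section{The Algorithm}\label{sec:alg}

Let $K\subseteq\R^D$ be convex. An \emph{oracle} for $K$ takes a finite set $W\subset\R^D$, and it returns a point of $K\cap\fh(W)$ or reports that there is none. The \emph{size} of the call is $|W|$. Let $G$ be a set of $n\ge1$ vectors. An \emph{obstruction} is a set $W\subseteq G$ with $K\cap\fh(W)=\emptyset$. We first show how to find a point of $K\cap\fh(G)$ or an obstruction using only small oracle calls. Then we apply this to both sides of an instance.

\subsection{Description of the Search}

We explore the tree of Lemma~\ref{lem:tree}, computing nodes only when we visit them. A global set $W\subseteq G$, initially empty, collects all assumptions seen so far. The procedure $\Search(\nu,E)$ takes a node $\nu$ and a linear subspace $E$, and we start it with the root and $\R^D$. For the current $W$, write
\[
C(\nu,E)=K\cap E\cap Z_\nu\cap\fh(W).
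\]
One oracle call finds a point in this set or shows that it is empty.

\smallskip\noindent\textbf{Case 1: $\nu$ is a leaf.}
If $C(\nu,E)$ contains a point, output it and halt the entire search. Otherwise, return.

\smallskip\noindent\textbf{Case 2: $\nu$ is an assumption.}
Add its vector to $W$, and call $\Search$ on the child, with the same $E$.

\smallskip\noindent\textbf{Case 3: $\nu$ is a query with vector $h$.}
If $E\subseteq h^\perp$, call $\Search(\nu^+,E)$ and return. Otherwise, first call $\Search(\nu^+,E\cap h^\perp)$. If $C(\nu,E)$ is now empty, return. If it contains a point $x$, call $\Search(\nu^+,E)$ when $\ip hx>0$, and $\Search(\nu^-,E)$ otherwise.

\smallskip
If the initial call returns, we output $W$.

\subsection{Running Time}

A branch of the recursion follows a path of the test tree. It is determined by the positions, among at most $L$ queries, at which it passes from $E$ to the proper subspace $E\cap h^\perp$. There are at most $D$ such positions. So the number of branches is at most
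\[
\sum_{j\le D}\binom Lj\le\Bigl(\frac{eL}D\Bigr)^D=\ell^{O(D)}.
\]
Each branch has $D^{O(1)}$ nodes. Hence $|W|$, the number of oracle calls, and the size of each call are all $\ell^{O(D)}$. By Lemma~\ref{lem:tree}(iii), the time outside the oracle is $\ell^{O(D)}n$.

\subsection{Correctness}

\begin{lemma}\label{lem:search}
The search outputs an obstruction, or a point of $K$ with at most $n/D^4$ conflicts in $G$.
\end{lemma}

\begin{proof}
When we visit a leaf, $W$ contains all assumptions above it. So a point found there reaches the leaf, and Lemma~\ref{lem:tree}(i) applies.

For the other outcome, we show by induction that $C(\nu,E)=\emptyset$ whenever $\Search(\nu,E)$ returns. This is immediate in Cases~1 and~2, and in Case~3 if $E\subseteq h^\perp$. In the remaining case, the first recursive call ensures that $C(\nu,E)$ misses $h^\perp$. Being convex, this set is then empty or lies strictly on the same side as $x$. The second call makes that side empty, and the other side stays empty because $W$ only grows. At the root, the claim says that $W$ is an obstruction.
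\end{proof}

\subsection{From Few Conflicts to None}

We now boost the accuracy, in the spirit of Schapire~\cite{Schapire}. The use of Radon points to square an error rate goes back to Clarkson et al.~\cite{CEMST}.

\begin{lemma}\label{lem:reduce}
There is a number $Q=\ell^{O(D)}$ such that we can find a point of $K\cap\fh(G)$ or an obstruction with fewer than $Q$ oracle calls and $Qn$ additional time. The calls and the obstruction have size at most $Q+n/(4Q^2)$.
\end{lemma}

\begin{proof}
Say that an algorithm has \emph{error} $\eps$ if, on every input set, it outputs an obstruction or a point of $K$ in conflict with at most an $\eps$-fraction of the set. The search has error $D^{-4}$.

Given an algorithm with error $\eps$, run it $D+2$ times as follows. Let $V\subseteq G$ be the set of elements in conflict with some earlier point. The input of the next run is $G$, together with $\lfloor n/|V|\rfloor$ copies of $V$ if $V\ne\emptyset$. If a run finds an obstruction, output it. Otherwise, output the Radon point of the $D+2$ points.

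Each input has size at most $2n$, so $|V|\le2(D+2)\eps n$. There are at least $n/(2|V|)$ copies of $V$, so each new point conflicts with at most $4\eps|V|$ elements of $V$. Thus at most $8(D+2)^2\eps^2n$ elements conflict with two of the points. By Lemma~\ref{lem:radon}, the new algorithm has error $8(D+2)^2\eps^2$.

This construction squares the quantity $8(D+2)^2\eps$, which initially is at most $1/2$. Applying it $2\ell$ times gives error at most $2^{-D^2}$. The time and the number of calls grow by a factor $2^{O(\ell^2)}$. The calls and the obstructions still have size $\ell^{O(D)}$.

Finally, run this last algorithm $D+2$ times on $G$, with $K$ replaced by $K\cap\fh(V)$. Again, $V$ is the set of elements in conflict with earlier points, so $|V|\le(D+2)2^{-D^2}n$. We simulate the oracle by adding $V$ to each call. If a run finds an obstruction $W$, then $W\cup V$ is an obstruction for $K$. Otherwise, no element conflicts with two of the points, and their Radon point lies in $K\cap\fh(G)$. Choose $Q=\ell^{O(D)}$ large enough to cover all costs, and note that $(D+2)2^{-D^2}\le1/(4Q^2)$.
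\end{proof}

\subsection{The Final Algorithm}

\begin{theorem}\label{thm:main}
Let $d\ge3$. Given a set $P$ of $n$ points and a set $\HH$ of $m$ halfspaces in $\R^d$, a deterministic algorithm finds a point of $\ch(P)\cap\fh(\HH)$, or a hyperplane strictly separating the two sets, in
\[
(\log d)^{O(d)}(n+m)
\]
time. More generally, it solves any instance of size $N$ in $\R^D$ in $(\log D)^{O(D)}N$ time.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:dual}, it suffices to prove the second claim. Let $(U,A)$ have size at most $N$. If $N\le4Q^3$, write the primal and the dual problem as linear programs in the coefficients of the conic combinations. Theorem~\ref{thm:lp} solves both in $Q^{O(1)}$ time. Otherwise, let $N'=N/(2Q^2)$, so that $N'\ge Q+N/(4Q^2)$.

We first show how to solve an instance $(U,W)$ with $|W|\le N'$. Apply Lemma~\ref{lem:reduce} with $K=K'_W$ and $G=-U$. To answer an oracle call $W'$, solve $(-W',W)$ recursively. A dual solution is the required point, and a primal solution shows that there is none. If the lemma returns a point, it is a dual solution of $(U,W)$. If it returns an obstruction $W'$, one more recursive call gives a primal solution of $(-W',W)$. This is also a primal solution of $(U,W)$, as $-W'\subseteq U$. In total, we make at most $Q$ recursive calls, each of size at most $N'$.

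To solve $(U,A)$, apply Lemma~\ref{lem:reduce} with $K=K_U$ and $G=A$, and answer each oracle call $W$ by solving $(U,W)$ as above. A returned point is a primal solution. For an obstruction $W\subseteq A$, solving $(U,W)$ gives a dual solution, which is also one for $(U,A)$.

The running time satisfies
\[
T(N)\le Q^2\,T\bigl(N/(2Q^2)\bigr)+O(Q^2N)\quad\text{for }N>4Q^3,
\]
and $T(N)=Q^{O(1)}$ otherwise. The total size halves from one level to the next, so $T(N)=Q^{O(1)}N$.
\end{proof}

\begin{corollary}\label{cor:lp}
A linear program with $d\ge3$ variables and $n$ constraints can be solved deterministically in $(\log d)^{O(d)}n$ time.
\end{corollary}

\begin{proof}
Suppose that we maximize $\ip fz$ subject to $\ip{a_i}z\le b_i$. Use coordinates $(z,w,\beta,t)\in\R^{2d+2}$, and let $c$ select $t$. Let $U$ consist of the vectors $(\pm e_j,0,0,0)$, $(0,a_i,b_i,0)$, and $(0,0,0,1)$. Let $A$ express the conditions
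\[
\ip{a_i}z\le b_it\ \text{ for all }i,\qquad w=tf,\qquad\ip fz\ge\beta.
\]
By linear programming duality, this instance has a primal solution exactly if the program has an optimum, and then $z$ is optimal. If it has none, drop the last two conditions and solve again. This tells whether the program is infeasible or unbounded.
\end{proof}

\subsection{A Randomized Version}

With random bits, sampling as in~\cite{Clarkson} can replace the tree. We sample both sides at once, so that they share the same $O(d)$ rounds.

\begin{theorem}\label{thm:rand}
ACIT can be solved by a Las Vegas algorithm in $O(d^2(n+m))+d^{O(1)}$ expected time, with the same output as in Theorem~\ref{thm:main}.
\end{theorem}

\begin{proof}
Let $(U,A)$ be an instance of size at most $N$. If $N\le D^{12}$, use Theorem~\ref{thm:lp}. This takes at most $D^b$ time, for a constant $b$. Otherwise, start with $V_U=V_A=\emptyset$ and repeat the following round.

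Draw samples $R_U$ from $U$ and $R_A$ from $A$, each by $\lceil\sqrt N(D\ln(N+1)+2)\rceil$ independent uniform draws. Solve $(R_U\cup V_U,\,R_A\cup V_A)$ recursively.
\begin{itemize}
\item If the result is a primal solution with at most $\sqrt N$ conflicts in $A$, record it and add these conflicts to $V_A$.
\item If it is a dual solution with at most $\sqrt N$ conflicts in $-U$, record it and add the corresponding elements of $U$ to $V_U$.
\end{itemize}
Once $D+2$ solutions of the same kind are recorded, output their Radon point.

All recorded primal solutions lie in the convex set $K_U$, and no element of $A$ conflicts with two of them. By Lemma~\ref{lem:radon}, their Radon point solves $(U,A)$. The same argument applies to dual solutions, with $K'_A$ and $-U$.

By Sauer's lemma, each side has at most $(N+1)^D$ distinct conflict sets. A union bound shows that, with probability at least $1-2e^{-2}>1/2$, the samples meet every conflict set with more than $\sqrt N$ elements. In that event, the round records a solution. At most $2D+3$ solutions are recorded, so the expected number of rounds is $O(D)$.

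A round takes $O(DN)$ time, plus one recursive call of size $O(D\sqrt N\log N)\le N^{2/3}$. So, for a constant $C$, the expected time satisfies
\[
T(N)\le CD^2N+CD\,T(N^{2/3}).
\]
Since $2CD\le N^{1/6}$, induction gives $T(N)\le2CD^2N+D^b\sqrt N$. Finally, $D^b\sqrt N\le N+D^{2b}$.
\end{proof}

\noindent\textbf{Remark.}
The bounds count arithmetic operations, not bit operations, and the hidden constants are far too large for practical use. The algorithm of~\cite{BM} also returns the closest pair of two disjoint polytopes, which ours does not. We leave open whether a deterministic algorithm can achieve $d^{O(1)}(n+m)$, or even $2^{O(d)}(n+m)$.

\begin{thebibliography}{99}\small

\bibitem{BM} L.~Barba and W.~Mulzer. Asymmetric convex intersection testing. arXiv:1808.06460, 2018.

\bibitem{Chan} T.~M. Chan. Improved deterministic algorithms for linear programming in low dimensions. \emph{ACM Trans. Algorithms}, 14(3), 2018.

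\bibitem{CM} B.~Chazelle and J.~Matou\v{s}ek. On linear-time deterministic algorithms for optimization problems in fixed dimension. \emph{J. Algorithms}, 21(3), 1996.

\bibitem{Clarkson} K.~L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{J. ACM}, 42(2), 1995.

\bibitem{CEMST} K.~L. Clarkson, D.~Eppstein, G.~L. Miller, C.~Sturtivant, and S.-H. Teng. Approximating center points with iterative Radon points. \emph{Internat. J. Comput. Geom. Appl.}, 6(3), 1996.

\bibitem{DR} D.~Dadush and A.~Ramachandran. Strongly polynomial frame scaling to high precision. arXiv:2402.04799, 2024.

\bibitem{DTK} I.~Diakonikolas, C.~Tzamos, and D.~M. Kane. A strongly polynomial algorithm for approximate Forster transforms and its application to halfspace learning. In \emph{Proc. STOC}, 2023. arXiv:2212.03008.

\bibitem{Forster} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. System Sci.}, 65(4), 2002.

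\bibitem{HKLM} M.~Hopkins, D.~M. Kane, S.~Lovett, and G.~Mahajan. Point location and active learning: Learning halfspaces almost optimally. In \emph{Proc. FOCS}, 2020.

\bibitem{KLM} D.~M. Kane, S.~Lovett, and S.~Moran. Generalized comparison trees for point-location problems. In \emph{Proc. ICALP}, 2018.

\bibitem{LTF} Y.~Li, J.~Tang, and C.~Fang. Strongly polynomial linear programming in $O(nm^2+m^{50})$ operations. arXiv:2612.15390, 2026.

\bibitem{Megiddo} N.~Megiddo. Linear programming in linear time when the dimension is fixed. \emph{J. ACM}, 31(1), 1984.

\bibitem{OpenAI} OpenAI. Preprint on deterministic strongly polynomial linear programming, 2026. Cited as reported in~\cite{LTF}.

\bibitem{Raghavan} P.~Raghavan. Probabilistic construction of deterministic algorithms: Approximating packing integer programs. \emph{J. Comput. System Sci.}, 37(2), 1988.

\bibitem{Schapire} R.~E. Schapire. The strength of weak learnability. \emph{Machine Learning}, 5(2), 1990.

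\bibitem{SV} T.~Strohmer and R.~Vershynin. A randomized Kaczmarz algorithm with exponential convergence. \emph{J. Fourier Anal. Appl.}, 15(2), 2009.

\end{thebibliography}
\end{document}
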